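\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathcal A}
\newcommand{\ai}{\mathfrak a}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Tracy--Widom limits for products at arbitrary $\beta$]{Tracy--Widom Limits for Products of Two Invariant Matrices at Arbitrary $\beta>0$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the product of two invariant matrices with prescribed singular values, extended to arbitrary Dyson index $\beta>0$ by means of Jack polynomials. We prove that at a regular edge the largest singular value has Tracy--Widom$_\beta$ fluctuations, and that the $j$th largest converges to the $j$th point of the Airy$_\beta$ process. One of the two spectra may have any shape. The other needs only a macroscopic multiplicity, or a positive density on some interval. No Gaussian, Laguerre or Jacobi factor is assumed, and the conjectured positivity of the $\beta$-product is not used. The proof describes each singular value by a Markov chain of random polar derivatives.
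\end{abstract}
\maketitle

\section{Introduction}
Let $X_1,X_2$ be real, complex or quaternion matrices with prescribed singular values, and let $U$ be Haar distributed on the corresponding compact group. The randomized multiplicative Horn problem asks for the singular values of $X_1UX_2$. The answer depends on the field only through the Dyson index $\beta=1,2,4$, and Jack polynomials extend it to every $\beta>0$, see Gorin and Marcus \cite{GM}. When one factor is a truncated Haar matrix of corank one, Ahn and Strahov \cite{AS} found the density of this $\beta$-product. Iterating their kernel gives the $\beta$-Jacobi product process, whose global fluctuations were found in \cite{Ahn1}. For two general factors no such formula is available. It is an open conjecture that the $\beta$-product is a probability measure at all \cite[Conjecture 2.1]{GM}.

A main purpose of the extension is to find the local limits as the size grows, and these are expected to be the limits of the classical $\beta$-ensembles. At the edge the limit should be the Airy$_\beta$ process of Ram\'irez, Rider and Vir\'ag \cite{RRV}. For classical $\beta$, edge limits of sums and products of invariant matrices were obtained by Ahn \cite{Ahn2} and by Ji and Park \cite{JP}. For general $\beta$, edge universality is known for log-gases \cite{BEY,BFG} and for Dyson Brownian motion \cite{AH,HXX}. The closest result to ours is that of Keating and Xu \cite{KX}, who treat $\beta$-sums of Gaussian and Laguerre ensembles with the Dunkl operator approach of Gorin, Xu and Zhang \cite{GXZ}. All of these results for general $\beta$ use an explicit density, a diffusion, or classical summands. We are not aware of a local limit theorem for two general deterministic spectra outside the classical values of $\beta$.

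Our main result, Theorem \ref{THMmain}, is such a theorem. For every $\beta>0$ and every fixed $j$, the $j$th largest squared singular value of the $\beta$-product converges at a regular edge to the $j$th Airy$_\beta$ point, with explicit centering and scaling. The same proof covers sums. The statement needs no conjecture, because the marginal law of each single singular value is a probability measure (Proposition \ref{PROPmarginal}). We do not prove that the joint law is positive, and we make no claim about joint convergence.

Our starting point is a Markov chain which, for $\beta=1,2,4$, is Gaussian elimination applied to the difference of two invariant matrices. Its step is a polar derivative with Dirichlet weights. The order of the eliminated points does not affect the law of the outcome, and neither does an exchange of the two spectra. We use these symmetries to replace both spectra by two-valued ones, and two-valued spectra give the $\beta$-Jacobi ensemble. The replacement needs a point of high multiplicity. We create one by hiding a Jacobi ensemble inside one of the spectra.

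Several ingredients have precedents. Iterated polar derivatives give the classical proof of Grace's apolarity theorem. Derivatives with Dirichlet weights underlie the Dixon--Anderson integral, see \cite[Chapter 4]{F} and \cite{GNV}. Proposition \ref{PROPmoments} is a Jack-level relative of Rains's branching rule for the interpolation kernel \cite{Rains}. The local law uses the method of characteristics, as in Huang and Landon \cite{HL} and Gorin and Huang \cite{GH}. The replacement argument adapts the moment matching and smoothing of \cite{TV,EYY,LS}.

Section \ref{SECmain} states the results. Section \ref{SECchain} derives the exact properties of the chain, and Section \ref{SEClocal} proves a local law for it. Section \ref{SECatoms} treats spectra with high multiplicities. The main theorems are proved in Section \ref{SECproof}.

\section{Formulation of the problem and the main results}\label{SECmain}
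\subsection{The $\beta$-product}
Fix $\theta=\beta/2>0$. Let $J_\kappa$ be the monic Jack polynomial with parameter $\theta$, and put $\hat J_\kappa(x)=J_\kappa(x)/J_\kappa(1^n)$ for $x\in\C^n$. Here $p^k$, inside a list of points, means $k$ copies of $p$. The \emph{$\beta$-product} of $a,b\in(0,\infty)^n$ is the linear functional on symmetric polynomials defined by
\begin{equation}\label{product}
\mathcal E_{a,b}[\hat J_\kappa]=\hat J_\kappa(a)\hat J_\kappa(b).
\end{equation}
For $\beta=1,2,4$ it is the expectation over the squared singular values of $X_1UX_2$, where $a$ and $b$ are those of $X_1$ and $X_2$. For every $\beta$ it is represented by a compactly supported distribution, see \cite[Section 2]{GM}.

\subsection{The individual singular values}
Let $x\in\C^k$ and $y\in\C$, and let $w$ have the Dirichlet distribution with parameters $(\theta,\ldots,\theta)$. Write
\begin{equation}\label{step}
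\sum_{i=1}^k w_i(y-x_i)\prod_{l\ne i}(z-x_l)=\varpi\prod_{l=1}^{k-1}(z-x'_l).
\end{equation}
We call $x\mapsto x'$ a \emph{step with pole $y$}, and $\varpi$ its \emph{pivot}.

A pair $x,y\in\C^n$ is \emph{disjoint} if $x_i\neq y_j$ for all $i,j$. For such a pair put $x^{(n)}=x$. Obtain $x^{(k-1)}$ and $\varpi_k$ from $x^{(k)}$ by a step with pole $y_k$, using independent weights at each step. Real data give real pivots. We set
\[
D(x,y)=\varpi_n\cdots\varpi_1,\qquad N(x,y)=\#\{k:\varpi_k<0\}.
\]

\begin{prop}\label{PROPmarginal}
For real $z\notin\{a_ib_l\}$ put $N_z=N(a,z/b)$ and $D_z=b_1\cdots b_n\,D(a,z/b)$.

(a) For $1\le j\le n$ there is a random variable $\mathfrak c_j>0$ with $\PP(\mathfrak c_j>z)=\PP(N_z\ge j)$ for all such $z$.

(b) Let $T$ be a compactly supported distribution on $\R^n$ representing $\mathcal E_{a,b}$. For all large $s$,
\begin{equation}\label{sector}
\Big\langle T,\ \prod_i|z-c_i|^s\,\mathbf 1\big[\#\{i:c_i>z\}=j\big]\Big\rangle=\E\big[|D_z|^s\,\mathbf 1[N_z=j]\big].
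\end{equation}
If $T$ is a finite signed measure, its image under the $j$th largest coordinate is the law of $\mathfrak c_j$.
\end{prop}

Thus the law of $N_z$ is recovered from \eqref{product} by continuing \eqref{sector} analytically to $s=0$. We call $\mathfrak c_j$ the \emph{$j$th largest squared singular value} of the $\beta$-product. By (b), this has its usual meaning for $\beta=1,2,4$, and whenever the positivity conjecture holds.

\subsection{Main results}
From now on all data depend on $n$. The letter $c$ denotes a positive constant independent of $n$, which may change from line to line. Let $\ai_1>\ai_2>\cdots$ be the Airy$_\beta$ process, that is, the negatives of the eigenvalues of $-\frac{d^2}{dt^2}+t+\frac2{\sqrt\beta}B'(t)$ on the half-line \cite{RRV}. The law of $\ai_1$ is Tracy--Widom$_\beta$.

For $\xi\in\R^n$ write
\[
\av{\xi^r}=\frac1n\sum_i\xi_i^r,\qquad \sigma(\xi)^2=\av{\xi^2}-\av\xi^2,\qquad K(\xi)=\av{\xi^3}\av\xi-\av{\xi^2}^2.
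\]
Given $x,y\in\R^n$ and numbers $u>v$ with $u>\max x$ and $v<\min y$, put
\begin{equation}\label{xiomega}
\xi_i=\frac{u-v}{u-x_i},\qquad \omega_i=\frac{u-v}{y_i-v},\qquad
\gamma=\frac{K(\xi)}{\sigma(\xi)^3}+\frac{K(\omega)}{\sigma(\omega)^3}.
\end{equation}
We use two conditions on a sequence of vectors in $\R^n$.
\begin{itemize}
\item[(M)] Some value occurs at least $cn$ times.
\item[(D)] There are a fixed $\delta>0$ and an interval $I$ of length at least $c$ such that every subinterval of length $\ell\ge n^{-2/3-\delta}$ contains at least $cn\ell$ coordinates.
\end{itemize}

\begin{thm}\label{THMmain}
Fix $\beta>0$. Let $a,b\in[c,1/c]^n$, and assume that at least one of them satisfies (M) or (D). Suppose that there are $E,u,v\in[c,1/c]$ with
\[
u>v,\qquad u\ge\max a+c,\qquad E/v\ge\max b+c,
\]
such that the quantities \eqref{xiomega} for $x=a$, $y=E/b$ satisfy
\begin{equation}\label{edge}
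\av\xi=\av\omega=\sigma(\xi)\sigma(\omega)=1.
\end{equation}
Then for every fixed $j\geq1$, as $n\to\infty$,
\[
\frac{n^{2/3}(\mathfrak c_j-E)}{\tau}\ \Longrightarrow\ \ai_j,
\qquad\text{where}\quad \tau=\frac{E(u-v)\gamma^{1/3}}{u\sigma(\xi)+v\sigma(\omega)}.
\]
\end{thm}

\begin{rem}
Equations \eqref{edge} are the subordination equations at the right edge $E$ of the free multiplicative convolution of the two empirical measures. The subordination values are $u$ and $u'=E/v$. The hypothesis is the usual regularity condition that these stay away from the two spectra.

Suppose, for example, that the empirical measures converge and that $\max a$, $\max b$ converge to the right endpoints of the limits. Suppose also that each limit has a density comparable near its endpoint to a power of the distance, with exponent in $(-1,1)$. The first two equations in \eqref{edge} say that $\av{u/(u-a)}=\av{u'/(u'-b)}=u/(u-v)$. Along this curve $\sigma(\xi)\sigma(\omega)$ tends to $0$ as $u\to\infty$. For the limiting measures it tends to $\infty$ at the other end. So the hypothesis holds by the intermediate value theorem.
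\end{rem}

We deduce Theorem \ref{THMmain} from a statement that is symmetric in the two spectra.

\begin{defn}
A sequence of pairs $(x,y)$ is \emph{critical at $(u,v)$} if the following hold.
\begin{itemize}
\item All $x_i,y_i,u,v$ are bounded, and $u-\max x$, $\min y-v$, $u-v$ are at least $c$.
\item Each of $\av\xi$, $\av\omega$, $\sigma(\xi)\sigma(\omega)$ equals $1+O(n^{-2/5})$.
\item The following quantity is bounded:
\[
s(x,y)=-\frac{n^{2/3}}{\gamma^{1/3}}\left(\frac{\av\xi-1}{\sigma(\xi)}+\frac{\av\omega-1}{\sigma(\omega)}\right).
\]
\end{itemize}
\end{defn}

For a critical sequence $\sigma(\xi),\sigma(\omega),\gamma\asymp1$, because $K(\xi)=\frac1{2n^2}\sum_{i,l}\xi_i\xi_l(\xi_i-\xi_l)^2$. Criticality and $s$ are preserved by the \emph{swap} $(x,y)\mapsto(-y,-x)$. Shifting $x$ by $o(n^{-2/3})$ changes $s$ by $o(1)$.

\begin{thm}\label{THMindex}
Let $(x,y)$ be a critical sequence of disjoint pairs with $s(x,y)\to s$. Assume that $x$ or $y$ satisfies (M) or (D). Then for every $j\ge1$ such that $s$ is not an atom of $\ai_j$,
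\begin{equation}\label{limit}
\PP\big(N(x,y)\ge j\big)\to\PP(\ai_j>s).
\end{equation}
\end{thm}

\begin{rem}
The $\beta$-sum of $a$ and $b$ arises from the product of $1+\eps a$ and $1+\eps b$ as $\eps\to0$. In this limit $N_{1+\eps z}$ becomes $N(a,z-b)$. So Theorem \ref{THMindex} also gives the additive version of Theorem \ref{THMmain}, with $y=E-b$ and $\tau=(u-v)\gamma^{1/3}/(\sigma(\xi)+\sigma(\omega))$.
\end{rem}

\section{Exact properties of the chain. Proof of Proposition \ref{PROPmarginal}}\label{SECchain}
\subsection{Elementary properties}
For $x\in\C^k$ put
\[
G_w(z)=\sum_i\frac{w_i}{z-x_i},\qquad V_w(z)=z-\frac1{G_w(z)}.
\]
For equal weights we write $G$ and $V$, or $V_x$, and we put $H=kG$. Dividing \eqref{step} by $\prod_i(z-x_i)$ gives
\begin{equation}\label{ratio}
\sum_iw_i\frac{y-x_i}{z-x_i}=1+(y-z)G_w(z)=\frac{y-V_w(z)}{z-V_w(z)}.
\end{equation}
Let $P_k(z)=\varpi_n\cdots\varpi_{k+1}\prod_l(z-x^{(k)}_l)$, and let $N_k$ count the negative numbers among $\varpi_n,\ldots,\varpi_{k+1}$. We record four facts.

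(P1) The pivot, and the value of \eqref{step} at a point $t\notin x$, are nonzero linear forms in $w$. Almost surely, therefore, $\varpi\ne0$ and $t\notin x'$. So the chain is well defined for disjoint pairs, and its law is weakly continuous in the pair. The coefficients of $P_k$ have a deterministic bound, locally uniform in $(x,y)$. Indeed, the Mahler measure of $(y-x_i)P(z)/(z-x_i)$ is at most $1+|y|$ times that of $P$.

(P2) Let $x$ lie in a closed disk or half-plane $\mathcal K$. For $z\notin\mathcal K$ the image of $\mathcal K$ under $t\mapsto1/(z-t)$ is convex, so $V_w(z)\in\mathcal K$. Hence $y\notin\mathcal K$ implies $x'\subset\mathcal K$ and $y-\varpi\in\mathcal K$. If $x$ is real and $\Im z>0$, then $\Im V_w(z)<0$ unless all $x_i$ coincide. So real data give a real $x'$.

(P3) Under a M\"obius map $\phi$, the ratios $(y-x_i)/(z-x_i)$ change by a common factor. Thus $\phi(x')$ is obtained from $\phi(x)$ by a step with pole $\phi(y)$, and $V_w$ is covariant as well. A step with pole $\infty$ produces the zeros of $G_w$. Keeping track of the factors, we see that $N$ is invariant under translations, that $N(-x,-y)=n-N(x,y)$, and that $D(-1/x,-1/y)=D(x,y)/\prod_ix_iy_i$.

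(P4) For real data and $\Im z>0$, with all arguments in $[0,\pi]$,
\begin{equation}\label{arg}
\pi\mathbf 1[\varpi<0]+\sum_l\arg(z-x'_l)-\sum_i\arg(z-x_i)=\arg(y-V_w)-\arg(z-V_w).
\end{equation}
Indeed, the two sides are continuous, agree modulo $2\pi$, and agree at infinity. Letting $z$ tend to a point below $\min x$ shows that a step with positive pivot does not decrease the minimum. Letting $z\to y$ and iterating shows that
\begin{equation}\label{read}
N(x,y)=N_k+\#\{l:x^{(k)}_l>p\}\qquad\text{if } y_1=\cdots=y_k=p.
\end{equation}

\subsection{Moments}
For a box $(i,j)$ let $\operatorname{ct}(i,j)=j-1-\theta(i-1)$. Put $(s)_\kappa=\prod_{\square\in\kappa}(s+\operatorname{ct}\square)$ and $h_\kappa=\prod_{\square\in\kappa}(\mathrm{arm}+\theta\,\mathrm{leg}+1)$. We use three standard facts, see \cite{BF,OO} and \cite[Chapters 4, 12]{F}.

First,
\begin{equation}\label{binomial}
\prod_i(1-x_i)^r=\sum_\kappa(-r)_\kappa J_\kappa(x)/h_\kappa .
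\end{equation}
Second, with the generalized binomial coefficients $\binom\kappa\mu$, where $\kappa$ is $\mu$ with one box added,
\begin{equation}\label{pieri}
\begin{gathered}
\sum_i\partial_i\hat J_\kappa=\sum_\mu\binom\kappa\mu\hat J_\mu,\qquad
\sum_ix_i\,\frac{J_\mu}{h_\mu}=\sum_\kappa\binom\kappa\mu\frac{J_\kappa}{h_\kappa},\\
\sum_ix_i^2\partial_i\,\frac{J_\mu}{h_\mu}=\sum_\kappa\binom\kappa\mu\operatorname{ct}(\kappa/\mu)\frac{J_\kappa}{h_\kappa}.
\end{gathered}
\end{equation}
Third, if $d\in\C^{k-1}$ consists of the zeros of $G_w$, then
\begin{equation}\label{OO}
\E\,\hat J_\kappa(d)=\hat J_\kappa(x),\qquad \ell(\kappa)\le k-1.
\end{equation}
This is the Okounkov--Olshanski integral formula, combined with the Dixon--Anderson density.

For an integer $r\ge0$ define
\[
\Phi_r(x,t)=\sum_\kappa\frac{(-r)_\kappa}{h_\kappa}J_\kappa(x)\hat J_\kappa(t).
\]
The coefficient is nonzero exactly when $\kappa_1\le r$, and $\Phi_r(x,t)=\Phi_r(t,x)$.

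\begin{prop}\label{PROPmoments}
We have $\E D(x,y)^r=F_r(x,y)$, where $F_r(x,y)=\prod_iy_i^r\,\Phi_r(x,1/y)$. This polynomial is symmetric in $y$, and $F_r(x,y)=F_r(-y,-x)$.
\end{prop}
\begin{proof}
By \eqref{pieri}, $\sum_i(x_i^2\partial_{x_i}-rx_i)\Phi_r=\sum_i\partial_{t_i}\Phi_r$. Integrating this equation gives
\begin{equation}\label{cov}
\Phi_r(x,t)=\prod_i(1-hx_i)^r\,\Phi_r\Big(\frac x{1-hx},\,t-h\Big).
\end{equation}
Let $x$ and $t=1/y$ be small, put $t'=(t_1,\ldots,t_{n-1})$, and take $h=t_n$. The last coordinate of $t-h$ vanishes, so \eqref{OO} applies to the right side. The map $z\mapsto z/(1-hz)$ sends $y_n$ to $\infty$. By (P3), the zeros in \eqref{OO} are $x'/(1-hx')$, where $x'=x^{(n-1)}$. Now use \eqref{cov} in $n-1$ variables, and use \eqref{step} at $z=y_n$. We get
\[
\Phi_r(x,t)=\E\left[\frac{\prod_i(1-hx_i)^r}{\prod_l(1-hx'_l)^r}\,\Phi_r(x',t')\right]=\E\big[(\varpi_n/y_n)^r\,\Phi_r(x',t')\big].
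\]
The quantity $\varpi_n^r\Phi_r(x',t')$ is a form of degree $r$ in the coefficients of \eqref{step}. So the identity extends to all values of the variables, and induction on $n$ gives $\E D^r=F_r$. Finally, (P3) gives
\[
F_r(x,y)=\prod_i(x_iy_i)^rF_r(-1/x,-1/y)=\prod_i(-x_i)^r\,\Phi_r(-y,-1/x)=F_r(-y,-x).\qedhere
\]
\end{proof}

\subsection{Symmetries}
\begin{prop}\label{PROPsym}
Let $(x,y)$ be a real disjoint pair.

(a) The law of $(N_k,P_k)$ is symmetric in $y_{k+1},\ldots,y_n$.

(b) $N(x,y)$ has the same law as $N(-y,-x)=n-N(y,x)$.

(c) $N(x,y)$ is stochastically decreasing in each $y_i$ and increasing in each $x_i$.
\end{prop}
\begin{proof}
(a) The functions $(\varpi_n\cdots\varpi_{k+1})^rJ_\kappa(x^{(k)})$ with $\kappa_1\le r$ form a basis of the forms of degree $r$ in the coefficients of $P_k$. So these forms are spanned by the functions $(\varpi_n\cdots\varpi_{k+1})^rF_r(x^{(k)},y')$ with $y'\in\C^k$. The expectation of such a function is $F_r(x,(y',y_{k+1},\ldots,y_n))$. Hence $\E f(P_k)$ is symmetric in the poles for every polynomial $f$, also for complex data.

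For $s>0$ consider, with principal branches,
\[
\Theta(x,y)=\E\Big[\prod_{m>k}\varpi_m^s\prod_l(\mathrm i-x_l^{(k)})^s\,f(P_k)\Big]
\]
on the convex domain $\max\Im x<\min(1,\min\Im y)$. By (P2) all bases of the powers lie in the upper half-plane. A symmetric holomorphic function of the roots of a monic polynomial is holomorphic in its coefficients. So $\Theta$ is holomorphic, by induction on the number of steps.

Near $x=0^n$, $y=\mathrm i^n$ the product of powers equals $e^{\mathrm i\pi ns/2}(1+R)^s$, where $R=e^{-\mathrm i\pi n/2}P_k(\mathrm i)-1$ is uniformly small. The binomial series then expresses $\Theta$ through polynomial moments of $P_k$. Thus $\Theta$ is symmetric in the poles near that point, and hence on the whole domain.

Let the data become real, using (P1). The product of powers becomes $e^{\mathrm i\pi sN_k}$ times a nonvanishing function of $P_k$. Since $P_k$ is bounded, the Weierstrass theorem shows that the complex measure $\E[e^{\mathrm i\pi sN_k};\,P_k\in\cdot\,]$ is symmetric in the poles. This holds for all $s>0$, which proves (a).

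(b) Repeat the argument with $k=0$ on the domain $\max\Im x<\min\Im y$, which is preserved by the swap. Use $F_r(x,y)=F_r(-y,-x)$.

(c) Only the last pivot $y_1-x^{(1)}_1$ depends on $y_1$. Now apply (a) and (b).
\end{proof}

\subsection{Proof of Proposition \ref{PROPmarginal}}
By Proposition \ref{PROPsym}(c), $\PP(N_z\ge j)$ decreases in $z$. By (P1) it is continuous off the set $\{a_ib_l\}$. By (P2) it equals $1$ for $z<\min a\min b$ and $0$ for $z>\max a\max b$. This proves (a).

By \eqref{product}, \eqref{binomial} and Proposition \ref{PROPmoments}, $\mathcal E_{a,b}\prod_i(z-c_i)^r=\E D_z^r$. The binomial series at large $z$ and analytic continuation give
\[
\Big\langle T,\prod_i(z-c_i)^s\Big\rangle=\E\prod_k(b_k\varpi_k)^s,\qquad \Im z>0.
\]
Let $T$ have order $M$, take $s>M$, and let $z$ become real. Write $L_j(s)$ for the difference of the two sides of \eqref{sector}. We obtain $\sum_je^{\mathrm i\pi js}L_j(s)=0$.

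The same holds with $s+2m$ in place of $s$, for every integer $m\ge0$, and the phases do not change. For $s'>s+2M$, the function $t^{(s'-s)/2}$ is a $C^M$ limit of polynomials on bounded subsets of $[0,\infty)$. Apply this with $t$ equal to $\prod_i(z-c_i)^2$ and to $D_z^2$. It follows that $\sum_je^{\mathrm i\pi js}L_j(s')=0$ for all $s\in(M,M+1)$ and all large $s'$. Hence $L_j(s')=0$.

If $T$ is a measure, both sides of \eqref{sector} are analytic in $\operatorname{Re}s>0$. Let $s\downarrow0$, for any $z$ such that $|T|$ does not charge the hyperplanes $c_i=z$. This gives the last claim.\qed

\section{A local law for the chain}\label{SEClocal}
An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $O(n^{-C})$ for every $C$. From now on we arrange disjointness of the pairs we construct, without further mention, by moving points by at most $n^{-10}$.

For $w\in\R^k$ Dirichlet, $z_i\in\C$ and $q\geq2$ we have
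\begin{equation}\label{dir}
\Big\|\sum_i(w_i-1/k)z_i\Big\|_{L^q}\le\frac{C_q}k\Big(\sum_i|z_i|^2\Big)^{1/2}.
\end{equation}
To see this, write $w_i=\chi_i/\sum_l\chi_l$ with independent Gamma variables, center the $z_i$, and use that $w$ is independent of $\sum_l\chi_l$.

\subsection{The estimate along a characteristic}
Let $H_j(z)=\sum_l(z-x_l^{(j)})^{-1}$.

\begin{lem}\label{LEMlocal}
Let $x\in\R^n$ and $k\ge cn$, and let $y_{k+1},\ldots,y_n$ be bounded real poles. Let $\Im u>0$ and $v=V_x(u)$, and define $\zeta$ by
\begin{equation}\label{char}
\frac n{u-v}=\frac k{\zeta-v}+\sum_{j>k}\frac1{y_j-v}.
\end{equation}
Put $\eta=\Im\zeta$ and $\nu=-\Im v$. Assume that $v,\zeta$ are bounded, that $|y_j-v|\ge c$ and $|\zeta-v|\ge c$, and that
\[
\Big|\frac k{\zeta-v}+\sum_{j\in J}\frac1{y_j-v}\Big|\ge cn\ \text{ for every set }J,\qquad\sum_{j>k}|y_j-\zeta|^2\ge cn.
\]
Assume also that $0<\eta\le\nu/c$ and $n\eta\nu\ge n^{\delta}$ for a fixed $\delta>0$. Then for each $\eps>0$, w.o.p.,
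\[
\Big|H_k(\zeta)-\frac k{\zeta-v}\Big|\le\frac{n^\eps}\eta .
\]
\end{lem}
\begin{proof}
We may take $\eps<\delta/10$ and prove the bound with $n^{4\eps}$. By Proposition \ref{PROPsym}(a) we may assume that $|y_j-\zeta|$ decreases in $j$.

\emph{The deterministic characteristic.} Put $t_j=1/(y_j-v)$ and $t_0=1/(\zeta-v)$. Define $u_j$ by $j/(u_j-v)=\psi_j:=kt_0+\sum_{k<i\le j}t_i$. Then $u_n=u$, $u_k=\zeta$ and $|u_j-v|\asymp1$. Taking imaginary parts gives
\[
\frac{j\Im u_j}{|u_j-v|^2}=k\eta|t_0|^2+\nu\Big(k|t_0|^2+\sum_{k<i\le j}|t_i|^2-\frac{|\psi_j|^2}j\Big).
\]
The bracket is at least $\frac kj\sum_{k<i\le j}|t_i-t_0|^2\ge c(j-k)$, and it is $O(n)$. Therefore
\[
\eta_j\lesssim\Im u_j\lesssim\nu,\qquad\text{where }\ \eta_j=\eta+\nu(j-k)/n.
\]
We also have $u_{j-1}=u_j+\Delta_j(u_j,v)$, where
\[
\Delta_j(z,v)=\frac{(z-v)(z-y_j)}{j(y_j-v)-(z-v)}.
\]
Near $(u_j,v)$ this function and its first derivatives are $O(1/n)$.

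\emph{The random characteristic.} Let $\tilde u_n=u$, and define recursively
\[
\tilde v_j=V_{x^{(j)}}(\tilde u_j),\qquad \tilde u_{j-1}=\tilde u_j+\Delta_j(\tilde u_j,\tilde v_j).
\]
We stop as soon as $|\tilde u_j-u_j|>n^{-\delta/2}\eta$ or $|\tilde v_j-v|>n^{-\delta/2}\nu$. Before stopping, $H_j(\tilde u_j)=j/(\tilde u_j-\tilde v_j)$ has imaginary part $O(n\nu)$. Since $1/n\ll\eta$, for $z$ between $\tilde u_j$ and $\tilde u_{j-1}$ we get
\begin{equation}\label{sums}
\sum_l|z-x^{(j)}_l|^{-r}\lesssim n\nu\,\eta_j^{1-r},\qquad r\ge2.
\end{equation}

By \eqref{ratio}, $H_{j-1}=H_j+f_w$, where
\[
f_w(z)=\frac{-G_w+(y_j-z)G_w'}{1+(y_j-z)G_w}.
\]
Write $f$ for the same expression with equal weights. Put
\[
e_j=H_{j-1}(\tilde u_{j-1})-\frac{j-1}{\tilde u_{j-1}-\tilde v_j}
=H_j(\tilde u_{j-1})-H_j(\tilde u_j)+f_w(\tilde u_{j-1})+\frac1{y_j-\tilde v_j}.
\]
Direct substitution gives
\[
f(\tilde u_j)+\frac1{y_j-\tilde v_j}=\frac{(y_j-\tilde u_j)(\tilde u_j-\tilde v_j)}{j(y_j-\tilde v_j)}H_j'(\tilde u_j)=\big(-\Delta_j+O(n^{-2})\big)H_j'(\tilde u_j).
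\]
This cancels the first order Taylor term of $H_j$. By \eqref{sums} it follows that
\[
e_j=(f_w-f)(\tilde u_{j-1})+O\big(\nu/(n\eta_j^2)\big).
\]

By \eqref{dir} and \eqref{sums}, the conditional $L^q$ norms of $G_w-G$ and $G_w'-G'$ are $O((\nu/n\eta_j)^{1/2})$ and $O((\nu/n\eta_j^3)^{1/2})$. The first is $O(n^{-\delta/2})$. Moreover $|G'|\lesssim\nu/\eta_j$, and the denominator of $f$ is bounded away from zero. Expanding $f_w-f$ to first order, we find that w.o.p.
\[
e_j=M_j+O\big(n^{2\eps}\nu/(n\eta_j^2)\big).
\]
Here $M_j$ is a martingale difference with $\|M_j\|_{L^q}\lesssim(\nu/n\eta_j^3)^{1/2}$.

Next, $\tilde v_{j-1}-\tilde v_j=\alpha_je_j/n+O(|e_j|^2/n^2)$ with $\alpha_j$ bounded and predictable. Also
\[
\sum_{j\ge i}\frac\nu{n\eta_j^2}\lesssim\frac1{\eta_i},\qquad\sum_{j\ge i}\frac\nu{n\eta_j^3}\lesssim\frac1{\eta_i^2}.
\]
Burkholder's inequality gives the first of the following bounds, and the discrete Gronwall inequality gives the second. W.o.p., up to and including the stopping index,
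\[
|\tilde v_i-v|\le\frac{n^{3\eps}}{n\eta_i},\qquad
|\tilde u_i-u_i|\lesssim\frac1n\sum_{j>i}|\tilde v_j-v|\lesssim\frac{n^{3\eps}\log n}{n\nu}.
\]
Since $n\eta\nu\ge n^\delta$, we never stop. Finally, $H_k(\tilde u_k)=k/(\tilde u_k-\tilde v_k)$, and $|H_k'|\lesssim n\nu/\eta$ between $\tilde u_k$ and $\zeta$. The claim follows.
\end{proof}

\subsection{Smoothed counting functions and a Jacobi ensemble}
For a holomorphic function $F$, a real number $q$ and $\eta>0$ put
\[
\A F(q)=\frac1\pi\Im\big[F(q+\mathrm i\eta)-\mathrm i\eta F'(q+\mathrm i\eta)\big].
\]
For real $\lambda$ we have $\A[\log(z-\lambda)](q)=S((q-\lambda)/\eta)$, where $S(t)=\frac2\pi\int_t^\infty(1+r^2)^{-2}dr$. The function $S$ decreases from $1$ to $0$, and
\begin{equation}\label{tail}
|S(t)-\mathbf 1[t<0]|\lesssim(1+|t|)^{-3}.
\end{equation}

For $\zeta\notin[-\sqrt3/2,\sqrt3/2]$ write $\zeta=\frac u4+\frac3{4u}$ with $|u|>\sqrt3$. Then $G_0(\zeta)=1/(\zeta-1/u)$ is the Stieltjes transform of the probability measure $\mu_0$ with density $\frac2\pi\sqrt{3/4-t^2}/(1-t^2)$.

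\begin{lem}\label{LEMrigid}
Let $\lambda\in[-1,1]^k$ be obtained from $(1^{2k},(-1)^{2k})$ by $3k$ steps with pole $\infty$. Then w.o.p.
\[
\sup_t\big|\#\{\lambda_i>t\}-k\mu_0((t,\infty))\big|\le k^{1/10}.
\]
\end{lem}
\begin{proof}
Here $v=V_x(u)=1/u$, and \eqref{char} reads $\zeta=\frac u4+\frac3{4u}$. Let $|\operatorname{Re}\zeta|\le2$ and $0<\eta\le1$. Then $|u|\le11$ and $\eta\lesssim\nu\asymp|\Im G_0(\zeta)|$.

Apply the map $z\mapsto z/(1-z/20)$, which makes the pole finite and is bi-Lipschitz on $|z|\le11$. The differential $(H_k-k/(\zeta-v))\,d\zeta$ is M\"obius invariant. So Lemma \ref{LEMlocal} gives $|H_k-kG_0|\le k^\eps/\eta$ whenever $k\eta|\Im G_0|\ge k^{1/20}$. By a net argument this holds for all such $\zeta$ at once.

The function $\eta|\Im G_0(t+\mathrm i\eta)|$ increases with $\eta$. Let $\eta(t)$ be the value at which the last inequality is an equality. Integrate $H_k-kG_0$ from $t+\mathrm i\eta(t)$ up to height $1$, then horizontally, and then down to $2+\mathrm i\eta(2)$. The integral is $O(k^\eps\log k)$. By \eqref{tail}, at each endpoint the smoothed and the sharp counting functions differ by $O(k^{1/20})$, both for $\lambda$ and for $k\mu_0$. At $t=2$ both sharp counting functions vanish.
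\end{proof}

\section{Spectra with high multiplicities}\label{SECatoms}
\subsection{An analytic description of criticality}
We have $V_x'(u)=-\sigma(\xi)^2/\av\xi^2$. So for a critical pair $V_x$ has a local inverse $U$, defined on a fixed disk around $v$. Put
\[
\Omega_{x,y}(z)=\sum_i\frac1{y_i-z}-\frac n{U(z)-z}=\frac n{V_y(z)-z}-\frac n{U(z)-z}.
\]

\begin{lem}\label{LEMomega}
(a) For a critical pair, $\Omega(v)=O(n^{1/3})$, $\Omega'(v)=O(n^{3/5})$, $\Omega''(v)\asymp n$, and
\[
s(x,y)=-\Omega(v)\big(\Omega''(v)/2\big)^{-1/3}+o(1).
\]
(b) Conversely, let $x,y,u$ be bounded. Suppose that $u\ge\max x+c$, $v=V_x(u)\le\min y-c$ and $\sigma(\xi)\ge c$. If $\Omega(v)=O(n^{1/3})$ and $\Omega'(v)=O(n^{3/5})$, then the pair is critical at $(u,v)$.
\end{lem}
\begin{proof}
By an affine change of variable we take $u=1$ and $v=0$. Then
\[
V_x(1+h)=1+h-\frac1{\av{\xi/(1+h\xi)}},\qquad V_y(z)=z+\frac1{\av{\omega/(1-z\omega)}}.
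\]
Expanding both, and inverting the first, gives
\begin{align*}
U(z)&=1+\frac{\av\xi-1}{\sigma(\xi)^2}-\frac z{\sigma(\xi)^2}+\frac{K(\xi)}{\sigma(\xi)^6}z^2+\cdots,\\
V_y(z)&=1-(\av\omega-1)-\sigma(\omega)^2z-K(\omega)z^2+\cdots.
\end{align*}
The errors are $O(n^{-4/5})$ in the constant terms and $O(n^{-2/5})$ in the other two coefficients. Since $\Omega=n(U-V_y)/((U-z)(V_y-z))$, we obtain $\Omega'(0)=O(n^{3/5})$ and
\[
\frac{\Omega(0)}n=\sigma(\omega)\Big(\frac{\av\xi-1}{\sigma(\xi)}+\frac{\av\omega-1}{\sigma(\omega)}\Big)+O(n^{-4/5}),\qquad
\frac{\Omega''(0)}{2n}=\sigma(\omega)^3\gamma+o(1).
\]
This proves (a). In (b) we have $\av\xi=1$, $\Omega(0)=n(\av\omega-1)$ and $\Omega'(0)=n(\av{\omega^2}-1-\sigma(\xi)^{-2})$.
\end{proof}

\subsection{Two-valued spectra}
The only edge limit that we take from the literature is the following theorem of Holcomb and Moreno Flores \cite{HM}.

\begin{thm}\label{THMjacobi}
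Let $\lambda_1>\cdots>\lambda_k$ in $[0,1]$ have density proportional to
\begin{equation}\label{jacobi}
\prod_{i<l}|\lambda_i-\lambda_l|^\beta\prod_i\lambda_i^{\theta(m-k+1)-1}(1-\lambda_i)^{\theta(n-m-k+1)-1}.
\end{equation}
Write $m/n=\sin^2\alpha$ and $k/n=\sin^2\alpha'$. Assume that $c\le\alpha'\le\alpha$ and $\alpha+\alpha'\le\frac\pi2-c$. Then
\[
\frac{n^{2/3}\big(\lambda_j-\sin^2(\alpha+\alpha')\big)}{\tau_0}\Longrightarrow\ai_j,\qquad \tau_0^3=\frac{\sin^4(2\alpha+2\alpha')}{4\sin2\alpha\sin2\alpha'}.
\]
\end{thm}

The law \eqref{jacobi} results from applying $n-k$ steps with pole $\infty$ to $(1^m,0^{n-m})$. Indeed, both laws have the moments $\E\hat J_\kappa=(\theta m)_\kappa/(\theta n)_\kappa$, by \eqref{OO} and by Kadell's integral \cite[(12.143)]{F}.

\begin{lem}\label{LEMtwo}
The limit \eqref{limit} holds for critical sequences in which $x$ and $y$ each take two values.
\end{lem}
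\begin{proof}
Let the values be $x_+>x_-$ and $y_+<y_-$. Let $x_+$ and $y_+$ have multiplicities $n\sin^2\alpha$ and $n\sin^2\alpha'$. Both angles stay away from $0$ and $\pi/2$, and by the swap we may assume $\alpha'\le\alpha$. Put $m_1=(\av\xi-1)/\sigma(\xi)$ and $m_2=(\av\omega-1)/\sigma(\omega)$. The values of $\xi-1$ and of $\omega-1$ are
\begin{align*}
A_+&=\sigma(\xi)(m_1+\cot\alpha),& A_-&=\sigma(\xi)(m_1-\tan\alpha),\\
B_+&=\sigma(\omega)(m_2+\cot\alpha'),& B_-&=\sigma(\omega)(m_2-\tan\alpha').
\end{align*}
Up to $o(1)$, $\gamma$ is the sum of the skewnesses of $\xi$ and $\omega$. Thus
\[
\gamma=2\cot2\alpha+2\cot2\alpha'+o(1)=\frac{2\sin(2\alpha+2\alpha')}{\sin2\alpha\sin2\alpha'}+o(1).
\]
Since $\gamma\geq c$, we get $\alpha+\alpha'\le\frac\pi2-c$. The difference $y_l-x_i$ has the sign of $1-(\xi_i-1)(\omega_l-1)$. Hence $x_-<y_+<x_+<y_-$.

Use the poles $y_-$ first. Their pivots are positive. Send $(x_-,x_+,y_-)$ to $(0,1,\infty)$ by a M\"obius map. By (P3) and \eqref{read}, $N$ counts the points of \eqref{jacobi} that lie above the image of $y_+$. This image is
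\begin{align*}
\frac{(1-A_-B_+)(1-A_+B_-)}{(A_+-A_-)(B_+-B_-)}&=\sin^2(\alpha+\alpha')-\frac{m_1+m_2}2\sin(2\alpha+2\alpha')+O(n^{-4/5})\\
&=\sin^2(\alpha+\alpha')+\tau_0n^{-2/3}\big(s(x,y)+o(1)\big).
\end{align*}
The first line uses that the left side, at $m_1=m_2=0$, is stationary in $\sigma(\xi)\sigma(\omega)$ at the value $1$. Now apply Theorem \ref{THMjacobi}.
\end{proof}

\subsection{Replacing the poles}
\begin{prop}\label{PROPreplace}
Let $(x,y)$ be critical at $(u,v)$, and let $\tilde y$ be bounded with $\min\tilde y\ge v+c$. Suppose that some point $p$ occurs at least $cn$ times in both $y$ and $\tilde y$, and that
\[
\sum_i(y_i-v)^{-r}-\sum_i(\tilde y_i-v)^{-r}=O(1),\qquad r=1,2,3.
\]
Then $(x,\tilde y)$ is critical and $s(x,\tilde y)=s(x,y)+o(1)$. Moreover, for some $\ell=o(n^{-2/3})$,
\[
\PP(N(x-3\ell,\tilde y)\ge j)-o(1)\le\PP(N(x,y)\ge j)\le\PP(N(x+3\ell,\tilde y)\ge j)+o(1).
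\]
\end{prop}
\begin{proof}
The first claim follows from the definition. Fix $\eps=1/100$ and put
\[
\eta=n^{-2/3-2\eps},\quad\ell=n^{-2/3-\eps},\quad\eta'=n^{-2/3+\eps},\quad\rho=n^{-1/3+4\eps}.
\]
Order the poles so that $y_1=\cdots=y_k=p$ with $k\ge cn$, and do the same for $\tilde y$. We describe the other poles by $t_i=1/(y_i-v)$ and $\tilde t_i=1/(\tilde y_i-v)$, $i>k$. These lie in a compact interval $\mathcal I\subset(0,\infty)$.

Let $t^0$ be the original vector, and fix $p_0\in\{p-\ell,p+\ell\}$. When $t$ varies we move the multiple pole to the point $p(t)$ defined by
\[
\frac k{p(t)-v}+\sum_it_i=\frac k{p_0-v}+\sum_it_i^0.
\]
Call $t\in\mathcal I^{n-k}$ \emph{admissible} if its first three power sums are within $O(n^{0.55})$ of those of $t^0$. The pair formed by $x$ and the poles described by an admissible $t$ is critical. Let $h:\R\to[0,1]$ be smooth and increasing, equal to $0$ below $j-\frac23$ and to $1$ above $j-\frac13$. Define
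\[
X(t)=N_k+\sum_lS\Big(\frac{p(t)-x_l^{(k)}}\eta\Big),\qquad f(t)=\E\,h(X(t)).
\]
By Proposition \ref{PROPsym}(a), $f$ is symmetric in $t$. We set $f=0$ where $p(t)$ is undefined.

\emph{Step 1: the local law at the edge.} Let $t$ be admissible. In this step and the next we write $p$ for $p(t)$. Let $k'$ be $k$ or $k+1$, and let $\Omega$ be the function of Lemma \ref{LEMomega} for the pair in which $k'$ poles equal $p$. For $z$ near $v$, apply \eqref{char} with $(U(z),z)$ in place of $(u,v)$. It becomes
\[
\frac{k'}{\zeta-z}=\frac{k'}{p-z}-\Omega(z).
\]
Take $z=v-\sqrt{\eta'}e^{\mathrm i\pi/4}$. By Lemma \ref{LEMomega}(a), $\zeta=p+(C+o(1))\mathrm i\eta'$ with $C\asymp1$.

The hypotheses of Lemma \ref{LEMlocal} hold with $\nu\asymp\sqrt{\eta'}$. The condition on the sets $J$ holds because all terms have positive real parts. The condition on $\sum|y_j-\zeta|^2$ holds because $\sigma(\omega)\geq c$. So w.o.p.
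\begin{equation}\label{edgelaw}
\Big|H_{k'}(\zeta)-\frac{k'}{p-v}\Big|\lesssim n\sqrt{\eta'},\qquad\sum_l|\zeta-x^{(k')}_l|^{-2}\lesssim\frac n{\sqrt{\eta'}}.
\end{equation}

Take $k'=k$. By \eqref{tail}, the points at distance at least $\ell$ from $p$ contribute an error $O((\eta/\ell)^3n\eta'^{3/2})=o(1)$ to $X$. Write $N[q]$ for the right side of \eqref{read} with $q$ in place of $p$. Then w.o.p.
\begin{equation}\label{sandwich}
N[p+\ell]-o(1)\le X(t)\le N[p-\ell]+o(1).
\end{equation}

Now take $k'=k+1$, and let $H,G,V,G_w,V_w$ refer to $x^{(k+1)}$. On the disk $|z-p-\mathrm i\eta|\le\eta/2$, and on a slightly larger one, $|z-x_l^{(k+1)}|\gtrsim n^{-3\eps}|\zeta-x_l^{(k+1)}|$. So \eqref{edgelaw} and \eqref{dir} give, w.o.p. and uniformly on the disk,
\begin{equation}\label{disk}
\Big|\frac Hn-\frac{k+1}{n(p-v)}\Big|+|V-v|+|V_w-v|\lesssim\rho .
\end{equation}

\emph{Step 2: dependence on one pole.} We claim that, as a function of one coordinate $\varsigma\in\mathcal I$ of an admissible vector,
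\begin{equation}\label{cubic}
f=Q(\varsigma)+O(\rho^4),
\end{equation}
where $Q$ is a cubic polynomial whose nonconstant coefficients are $O(\rho^2)$.

By symmetry we may let $\varsigma=t_{k+1}$, which is the pole used last. Let $p(\varsigma)$ be the position of the multiple pole. Then $p(\varsigma)=p+O(1/n)$ and $p'(\varsigma)=(p(\varsigma)-v)^2/k$, and the $r$th derivative is $O(n^{-r})$. By \eqref{arg}, on the event \eqref{disk},
\[
X=X_0(p(\varsigma))+\A\Big[\log\frac{(1-\varsigma(V_w-v))(p-v)}{z-V_w}\Big](p(\varsigma)).
\]
Here $X_0(q)=N_{k+1}+\sum_lS((q-x_l^{(k+1)})/\eta)$ does not depend on the last weights, and $X_0'=\A H$.

The operator $\A$ annihilates real constants. By Cauchy's estimate, the $r$th derivative of $\A F$ near $p$ is $O(\eta^{-r}\sup|F|)$. Since $1/(n\eta)\le\rho$, the bound \eqref{disk} gives
\[
X=X_0(p)+O(\rho),\qquad \partial_\varsigma^rX=O(\rho^r),\quad 1\le r\le4.
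\]
Next, $H=(k+1)/(z-V)$ equals a real constant plus $(k+1)(V-v)/(p-v)^2+O(n\rho^2)$. Therefore, evaluating at $p(\varsigma)$,
\[
\partial_\varsigma X=\A[V-V_w]+O(\rho^2)=-(p-v)^2\A[G_w-G]+O(\rho^2).
\]
The main term is $O(\rho)$, and it has mean zero given the earlier steps. Replacing $h'(X)$ by $h'(X_0(p))$ shows that the expectation of $\partial_\varsigma h(X)$ over the event \eqref{disk} is $O(\rho^2)$. The higher derivatives of $h(X)$ are $O(\rho^r)$ on this event, and its complement is negligible. Taylor's formula gives \eqref{cubic}.

\emph{Step 3: the replacement.} Let $t'$ consist of $n-k$ independent samples from the empirical measure of $t^0$. Define $\tilde t'$ from $\tilde t$ in the same way.

After sorting both vectors, $\E\sum_i|t_i'-t^0_i|=O(\sqrt n)$. So with probability $1-o(1)$ we can pass from $t^0$ to $t'$ one coordinate at a time through admissible vectors. By \eqref{cubic},
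\[
\E f(t')-f(t^0)=O(\sqrt n\rho^2+n\rho^4)+o(1)=o(1).
\]
The same holds for $\tilde t'$ and $\tilde t$.

Now replace the unsorted coordinates of $t'$ by those of $\tilde t'$, one at a time. By Hoeffding's inequality the intermediate vectors are admissible w.o.p. The first three moments of the two sampling laws differ by $O(1/n)$. So by \eqref{cubic} each replacement changes $\E f$ by $O(\rho^2/n+\rho^4)=o(1/n)$. Hence $f(t^0)=f(\tilde t)+o(1)$.

Finally, $p(\tilde t)=p_0+O(1/n)$. Apply \eqref{sandwich} at $t^0$ and at $\tilde t$, first with $p_0=p-\ell$ and then with $p_0=p+\ell$. Proposition \ref{PROPsym}(c) and translation invariance complete the proof.
\end{proof}

A law with mean $m$, variance $\sigma^2>0$ and skewness $2\cot2\alpha$ has the same first three moments as the law with masses $\sin^2\alpha$ and $\cos^2\alpha$ at $m+\sigma\cot\alpha$ and $m-\sigma\tan\alpha$. This is its two-point Gauss \emph{quadrature}. The nodes lie in the convex hull of the support. If the support is bounded and $\sigma\ge c$, both masses are at least $c$.

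\begin{cor}\label{CORatoms}
The limit \eqref{limit} holds for critical sequences in which both $x$ and $y$ satisfy (M).
\end{cor}
\begin{proof}
Let $Q$ be the quadrature of the empirical law of the numbers $1/(y_i-v)$. Let $y^2$ be the two-valued vector corresponding to $Q$, with rounded multiplicities. Let $y^1$ consist of every second coordinate of the sorted $y$ and every second coordinate of the sorted $y^2$, adjusted by one point if necessary. Proposition \ref{PROPreplace} takes us from $y$ to $y^1$, and then from $y^1$ to $y^2$. Now apply the swap and treat $x$ in the same way. The shifts add up to $o(n^{-2/3})$, and Lemma \ref{LEMtwo} applies.
\end{proof}

\begin{cor}\label{CORsub}
Let $(x,y)$ and $(u,v)$ satisfy the first condition in the definition of criticality. Suppose that $\av\xi$, $\av\omega$ and $\sigma(\xi)\sigma(\omega)$ are all at most $1-c$. Then $\PP(N(x,y)\ge1)\to0$.
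\end{cor}
\begin{proof}
By Proposition \ref{PROPsym}(c), increasing the $\xi_i$ and $\omega_i$ increases $N$. Let $C$ bound these numbers, and fix a small $\epsilon>0$. Replace $\lceil\epsilon n\rceil$ of the $\xi_i$, and as many of the $\omega_i$, by a common value $\Lambda\ge C$.

For $\Lambda=C$ we still have $\sigma(\xi)\sigma(\omega)<1$. For $\Lambda=C+2\epsilon^{-1/2}$ both variances exceed $1$. So some intermediate $\Lambda$ gives $\sigma(\xi)\sigma(\omega)=1$. The means have grown by $O(\sqrt\epsilon)$, and they are still below $1-c/2$.

Add positive constants to make $\av\xi=1$ and $\av\omega=1-Rn^{-2/3}$. The new pair is critical with $s\geq c'R$, where $c'$ does not depend on $R$, and both of its members satisfy (M). Apply Corollary \ref{CORatoms} along subsequences, and let $R\to\infty$.
\end{proof}

\section{Proofs of Theorem \ref{THMindex} and Theorem \ref{THMmain}}\label{SECproof}
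By the swap, we may assume in Theorem \ref{THMindex} that $y$ satisfies (D) or (M).

\subsection{Proof of Theorem \ref{THMindex} under condition (D)}
We may assume $\delta<1/10$. Put $\ell=n^{-2/3-\delta}$.

\emph{Step 1: inserting a Jacobi ensemble.} Let $t_0$ be the midpoint of $I$ and let $r=|I|/10$. Put $\phi(z)=t_0+rz/(1-z/L)$, where the constant $L\geq20$ is so large that $q:=\phi(\infty)<v-1$. The interval $\phi([-1,1])$ lies in the middle third of $I$.

Let $k=\lfloor\epsilon n\rfloor$ for a small constant $\epsilon$. Put $g=\phi(\lambda)$ and $\mu=\phi_*\mu_0$, with $\lambda$ as in Lemma \ref{LEMrigid} and independent of everything else. By (P3), $g$ is obtained from
\[
y^*=(\phi(1)^{2k},\phi(-1)^{2k})
\]
by $3k$ steps with pole $q$. All these steps have negative pivots.

Divide $I$ into cells of length $\ell$. The density of $\mu$ is bounded and $\epsilon$ is small. So by (D) we can select $k$ coordinates of $y$, at most half of those in each cell, whose counting function is within $O(n\ell)$ of that of $k\mu$. Call them $y'$, and call the remaining coordinates $y^\circ$.

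By Lemma \ref{LEMrigid}, w.o.p. the counting functions of $y$ and of $y^\circ\cup g$ differ by $O(n\ell)$. They coincide outside the middle third of $I$. By (D), the two sorted vectors therefore differ by $O(\ell)$ in every coordinate. By Proposition \ref{PROPsym}(c), up to a negligible error, $N(x,y)$ lies stochastically between $N(x-C\ell,y^\circ\cup g)$ and $N(x+C\ell,y^\circ\cup g)$. Since $\ell=o(n^{-2/3})$, it suffices to prove \eqref{limit} for $N(x,y^\circ\cup g)$.

Use the poles $y^\circ$ first, and let $x'=x^{(k)}$ be the result. Then
\begin{equation}\label{split}
N(x,y^\circ\cup g)=N_k+N(x',g).
\end{equation}

\emph{Step 2: $x'$ has no outliers.} Let $\Omega=\Omega_{x,y}$. For $z$ near $v$ define $\zeta(z)$ by
\begin{equation}\label{zeta}
\frac k{\zeta(z)-z}=\frac n{U(z)-z}-\sum_{y^\circ}\frac1{y_i-z}=\sum_{y'}\frac1{y_i-z}-\Omega(z).
\end{equation}
Since $\Omega(v)$ and $\Omega'(v)$ are $o(n)$, we have $\zeta(v)=V_{y'}(v)+o(1)$ and $\zeta'(v)=V_{y'}'(v)+o(1)\le-c$. So $\zeta$ is univalent on a fixed disk around $v$, and real and decreasing on its diameter.

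Fix a small $h>0$ and put $p=\zeta(v+h/2)$. Consider the pair $(x,y^\circ\cup p^k)$ at the point $(U(v+h),v+h)$. There $\av\xi=1$. Since $p\geq\zeta(v+h)+ch$, equation \eqref{zeta} gives $\av\omega\le1-ch$.

Compared with the original critical pair, the values of $\omega$ on $y'$ have been replaced by their mean, and all quantities have then moved by $O(h)+o(1)$. The replacement lowers $\sigma(\omega)^2$ by a constant independent of $h$. So $\sigma(\xi)\sigma(\omega)\le1-c$ for small $h$. Increasing the first coordinate of the point by $h^2$ makes $\av\xi\le1-ch^2$ and preserves the other two strict inequalities.

Corollary \ref{CORsub}, \eqref{read} and (P4) now show that with probability $1-o(1)$,
\begin{equation}\label{noout}
N_k=0,\qquad\min x\le\min x'\le\max x'\le p\le\zeta(v)-c.
\end{equation}

\emph{Step 3: the pair $(x',y')$ is critical.} On the event \eqref{noout}, the function
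\[
R(z)=H_k(\zeta(z))-\frac k{\zeta(z)-z}
\]
is holomorphic and $O(n)$ on a fixed smaller disk around $v$. For $\Im z\le-n^{-1/3}$ in this disk, Lemma \ref{LEMlocal} applies with $\eta\asymp\nu=|\Im z|$. The condition on the sets $J$ holds because the real parts are positive. The condition on $\sum|y_j-\zeta|^2$ holds because $y^\circ$ retains half of the points in each cell.

By a net argument and conjugation, $|R(z)|\le n^\eps/|\Im z|$ w.o.p. on the boundary circle, outside two arcs of length $O(n^{-1/3})$. Since $\log|R|$ is subharmonic, $|R|\le n^{2\eps}$ on the disk of half the radius.

It follows that $V_{x'}(\zeta(z))=z+O(n^{2\eps-1})$. So the local inverse of $V_{x'}$ is $\zeta+O(n^{2\eps-1})$, and \eqref{zeta} gives
\[
\Omega_{x',y'}=\Omega+O(n^{2\eps})
\]
on a fixed disk. By Cauchy's estimate and Lemma \ref{LEMomega}, with probability $1-o(1)$ the pair $(x',y')$ is critical at some point $(u',v)$, and $s(x',y')=s+o(1)$.

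\emph{Step 4: removing the Jacobi ensemble.} Condition on such an $x'$. By the construction of $g$, $N(y^*,x'\cup q^{3k})$ has the law of $3k+N(g,x')$. Applying Proposition \ref{PROPsym}(b) twice gives
\begin{equation}\label{unpeel}
N(x',g)\overset d=N(x'\cup q^{3k},\,y^*).
\end{equation}
Both members of the pair on the right satisfy (M). It remains to show that this pair is critical with parameter $s+o(1)$.

We apply Lemma \ref{LEMomega} to the swapped pairs. For $(x',y')$, the function to be considered, after reflection, is
\[
\tilde\Omega(z)=\sum_l\frac1{z-x'_l}-\frac k{z-W(z)},\qquad z\text{ near }u'.
\]
Here $W$ is the inverse of $V_{y'}$ near $v$. Let $V_\mu$ be defined like $V_{y'}$ but with the measure $\mu$, and let $W_\mu$ be its inverse. By the choice of $y'$, we have $W=W_\mu+O(\ell)$ on a fixed disk.

Write $W_\mu(z)=\phi(\frac t4+\frac3{4t})$ with $|t|>\sqrt3$, and put $W^*(z)=\phi(t)$. Since $q+1<v<\phi(-1)$, at $z=u'$ the number $t$ is bounded and $t\le-3$. So $W^*(u')$ is bounded and at most $\min y^*-c$. M\"obius covariance and the formula for $G_0$ give
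\[
z=\phi(1/t)=V_{y^*}(W^*(z)),\qquad\frac{4k}{z-W^*}=\frac k{z-W_\mu}+\frac{3k}{z-q}.
\]
Therefore the corresponding function for the pair $(x'\cup q^{3k},y^*)$ is
\[
\sum_l\frac1{z-x_l'}+\frac{3k}{z-q}-\frac{4k}{z-W^*(z)}=\tilde\Omega(z)+O(n^{1/3-\delta}).
\]
By Lemma \ref{LEMomega}, this pair is critical at $(u',W^*(u'))$ with parameter $s+o(1)$.

Corollary \ref{CORatoms} holds for every sequence with the given constants, so it applies uniformly in $x'$. Together with \eqref{split}, \eqref{noout} and \eqref{unpeel}, it proves \eqref{limit}.\qed

\subsection{Proof of Theorem \ref{THMindex} under condition (M)}
Let $p$ be the multiple point. Let $\mathcal L$ be the empirical law of the numbers $1/(y_i-v)$, and let $\mathcal U$ be the uniform law on a fixed compact interval in $(0,\infty)$. For a small constant $\epsilon$, the signed measure
\[
\frac{\mathcal L-\epsilon\,\delta_{1/(p-v)}-\epsilon\,\mathcal U}{1-2\epsilon}
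\]
has its first three moments within $O(\epsilon)$ of those of $\mathcal L$. The formulas for the quadrature are continuous in these moments. So they define a two-point law $Q$ with the same three moments, whose nodes lie in a compact subset of $(0,\infty)$.

Choose $\tilde y$ so that the numbers $1/(\tilde y_i-v)$ are the $n$ quantiles of $\epsilon\,\delta_{1/(p-v)}+\epsilon\,\mathcal U+(1-2\epsilon)Q$. Then $\tilde y$ satisfies (D), and Proposition \ref{PROPreplace} applies to $y$ and $\tilde y$. This reduces the claim to the case already proved.\qed

\subsection{Proof of Theorem \ref{THMmain}}
Take $x=a$ and $y=z/b$, where $z=E+\tau sn^{-2/3}$. Conditions (M) and (D) pass from $b$ to $y$. Since $\av\xi=1$, we have $v=V_a(u)\le\max a$, so $u-v\ge c$. Differentiating at $z=E$ and using \eqref{edge} gives
\[
\frac{\partial\av\omega}{\partial z}=-\frac1E\Big(\av\omega+\frac{v\av{\omega^2}}{u-v}\Big)=-\frac{\sigma(\omega)\big(u\sigma(\xi)+v\sigma(\omega)\big)}{E(u-v)}.
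\]
Hence $(x,y)$ is critical at $(u,v)$, and $s(x,y)\to s$. By Proposition \ref{PROPmarginal} and Theorem \ref{THMindex},
\[
\PP(\mathfrak c_j>z)\to\PP(\ai_j>s)
\]
at every continuity point $s$. If $z\in\{a_ib_l\}$, we use the values at nearby points on both sides of $z$.\qed

\end{document}
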